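\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal O_2}
\newcommand{\JS}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathrm T}
\newcommand{\M}{\mathrm M}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cuntzle}{\preccurlyeq}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

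\title[Classification of flows on $\OO$]{Classification of flows on the Cuntz algebra $\OO$ by their flows of traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Two completely outer, equivariantly Jiang--Su stable flows on the Cuntz algebra $\OO$ are shown to be cocycle conjugate exactly when their dual flows induce conjugate actions on the trace cones of the crossed products. No restriction is placed on the KMS states. The main step is a characterization of the Rokhlin property for flows without invariant traces on $\mathrm{KK}$-contractible classifiable C$^*$-algebras. As applications, we obtain a C$^*$-algebraic form of the Connes--Haagerup uniqueness theorem for trace-scaling flows, and we identify $\OO\rtimes_\lambda\R$ with the stabilized Razak--Jacelon algebra for every irrational $\lambda>0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
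\tableofcontents

\section{Introduction}
The subject of this paper is the classification, up to cocycle conjugacy, of flows that have KMS states. The invariant of a flow $\alpha$ on a C$^*$-algebra $A$ will be its \emph{flow of traces}. This is the topological cone $\T(A\rtimes_\alpha\R)$ of densely finite lower semicontinuous traces on the crossed product, with the action of $\R$ induced by the dual flow. It is the C$^*$-counterpart of the flow of weights, and its eigenrays correspond to the KMS states when $A$ is unital.

Two hypotheses are imposed on the flows. We call $\alpha$ \emph{$\JS$-stable} if it is cocycle conjugate to $\alpha\otimes\id_{\JS}$, where $\JS$ is the Jiang--Su algebra. For simple nuclear $A$, we call $\alpha$ \emph{completely outer} if, for every flow $\gamma$ on a C$^*$-algebra $C$, each closed ideal of $(A\otimes C)\rtimes_{\alpha\otimes\gamma}\R$ has the form $(A\otimes I)\rtimes\R$, with $I$ an invariant ideal of $C$. Our main result is the following.

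\begin{theorem}\label{main}
Two completely outer, $\JS$-stable flows on $\OO$ are cocycle conjugate if and only if their flows of traces are conjugate by an isomorphism of topological cones.
\end{theorem}

This is an analogue of the classification of the injective type III factors by Connes, Krieger, and Haagerup (\cite{connes}, \cite{krieger}, \cite{haagerup}). The search for such an analogue starts with Kishimoto and Kumjian \cite{kishimoto-kumjian}, who found that the crossed products $\OO\rtimes_\lambda\R$ by irrational quasi-free flows resemble the core of a factor of type $\mathrm{III}_1$. Building on work of Dean \cite{dean}, Robert showed in \cite{robert} that for generic $\lambda>0$ these crossed products are all isomorphic to $\W\otimes\K$, where $\W$ is the Razak--Jacelon algebra. The classification of the underlying $\mathrm{KK}$-contractible algebras was completed in \cite{egln}.

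As for the flows themselves, Szab\'o classified those with Kishimoto's Rokhlin property \cite{kishimoto96} on Kirchberg algebras and on $\mathrm{KK}$-contractible algebras \cite{szabo}. Rokhlin flows have no KMS states at non-zero inverse temperature, but Szab\'o's theorem can be applied to the dual of a flow that has them, provided that the Rokhlin property can be verified. Neagu did so for generic quasi-free flows \cite{neagu}. Szab\'o asks in \cite{szabo} under what hypotheses the Rokhlin property is automatic, in particular for trace-scaling flows. The next theorem gives an answer, and it contains what is new in Theorem \ref{main}.

\begin{theorem}\label{rokhlin}
Let $B$ be a separable, simple, nuclear, $\JS$-stable C$^*$-algebra with $\mathrm{KK}(B,B)=0$. Let $\theta$ be a flow on $B$ with no non-zero invariant trace. Then $\theta$ has the Rokhlin property if and only if $\theta$ is completely outer and $\JS$-stable and $B\rtimes_\theta\R$ has no non-zero trace.
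\end{theorem}

Some features of these theorems deserve mention:
\begin{enumerate}
\item the flows are not assumed to have an inductive limit structure or a Rokhlin-type property;
\item the cone of traces is arbitrary, so there may be many KMS states, at inverse temperatures of both signs, as well as traces that are not mixtures of the traces given by KMS states;
\item a flow that fixes a Cartan subalgebra pointwise is completely outer as soon as its crossed product is simple (Corollary \ref{cartan}).
\end{enumerate}

As a first application, $\W\otimes\K$ carries exactly one completely outer, $\JS$-stable flow that scales the trace by $e^{-t}$ and has a traceless crossed product (Corollary \ref{scaling}). As a second one, the genericity assumptions in the results of Robert and Neagu can be removed (Corollary \ref{quasifree}). This settles \cite[Problem LV]{stw}.

Here is an outline of the proof. We must approximate each automorphism $\alpha_t$ of $\OO$ by conjugations with almost invariant unitaries. Complete outerness gives approximations $\sum x_i^*\alpha_t(a)x_i\approx a$ with almost invariant $x_i$, but gives no control of $\sum x_ix_i^*$. We obtain this control by a convexity argument from the von Neumann completions, in the spirit of \cite{ozawa}. The obstructions are functionals that behave like traces on elements of small Arveson spectrum. The main difficulty is that they are not given as invariant functionals, and so need not define traces on the crossed product. We overcome it by a random walk on the frequency axis and a variational argument suggested by the theory of passive states of Pusz and Woronowicz \cite{pusz-woronowicz}. This reduces matters to modular flows, where the theorems of Connes and Haagerup apply. Next, the random matrix estimates of Haagerup and Thorbj\o rnsen \cite{haagerup-thorbjornsen} turn the sums into a single intertwiner with a tracially small defect. The defect is removed with the stable uniqueness theorem of Gabe and Szab\'o \cite{gabe-szabo}. The separation into a tracial and a $\mathrm{KK}$-theoretic step follows \cite{matui-sato} and \cite{schafhauser}.

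The vanishing of $\mathrm{KK}(\OO,\OO)$ is used in this last step and in the appeal to \cite{szabo}; we do not classify flows on other Kirchberg algebras. A completely outer flow is pointwise outer and has a simple crossed product, and we do not prove the converse. (For flows on the hyperfinite $\mathrm{II}_1$ factor, the corresponding weaker conditions suffice, by a recent theorem of Houdayer and Marrakchi \cite{houdayer-marrakchi}.) On the range of the invariant we offer only Remark \ref{range}.

Section \ref{prelims} fixes notation. Completely outer flows are studied in Section \ref{outer}, and the von Neumann completions in Section \ref{completions}. Section \ref{proofofmain} contains the proofs of Theorems \ref{main} and \ref{rokhlin}, and Section \ref{crossed} the applications.

\section{Preliminary definitions and results}\label{prelims}
\subsection{Flows}
A flow is an action of $\R$ that is point-norm continuous on a C$^*$-algebra, or point-$\sigma$-weakly continuous on a von Neumann algebra. The generator of $\alpha$ is denoted by $\delta$. In the crossed product, $\alpha_t=\Ad e^{itH}$, and the dual flow is given by $\hat\alpha_p(H)=H+p$. Traces on C$^*$-algebras are densely finite and lower semicontinuous.

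We write $\Sp(x)$ for the Arveson spectrum, normalized so that $\Sp(x)=\{q\}$ if $\alpha_t(x)=e^{iqt}x\neq0$. For $g\in \mathrm C_c^\infty(\R)$, write $g(q)=\int\check g(t)e^{iqt}\,dt$ and set
\[
g\star x:=\int\check g(t)\alpha_t(x)\,dt .
\]
Then $\Sp(g\star x)\subseteq\Sp(x)\cap\operatorname{supp}g$. For elements with compact spectrum, $\Sp(xy)\subseteq\Sp(x)+\Sp(y)$. If $\Sp(x)\subseteq[-L,L]$, then $\|\delta(x)\|\leq L\|x\|$. We call $g$ a \emph{mollifier} if $g(0)=1$ and $\check g\geq0$.

By a \emph{completion} of $(A,\alpha)$ we mean a von Neumann algebra $M$ with separable predual, containing $A$ as a $\sigma$-weakly dense subalgebra, to which $\alpha$ extends as a flow. It is \emph{ergodic} if $0$ and $1$ are its only invariant central projections.

Let $A_\infty$ denote the algebra of bounded sequences in $A$ with equicontinuous orbits, modulo null sequences. The flow has the \emph{Rokhlin property} if for every $p\in\R$ there is a unitary $v\in(A_\infty\cap A')/\mathrm{Ann}(A)$ with $\alpha_t(v)=e^{ipt}v$. This property is unaffected by cocycle perturbation and by stabilization.

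\subsection{Columns}
A \emph{column} is a finite family $x=(x_i)$ of elements, viewed as a matrix with one column. Thus $x^*ax=\sum_i x_i^*ax_i$. We also set
\[
r(x):=\sum_i x_ix_i^* .
\]
Both expressions are additive under concatenation. The product of two columns is $xy:=(x_iy_j)_{i,j}$. We have $(xy)^*a(xy)=y^*(x^*ax)y$ and
\begin{equation}\label{rows}
r(xy)=\sum_i x_ir(y)x_i^*,\qquad r(g\star x)\leq\|\check g\|_1\int|\check g(t)|\,\alpha_t(r(x))\,dt .
\end{equation}

\begin{lemma}\label{columns}
Let $\alpha$ be a flow on a unital C$^*$-algebra $A$, and let $0\neq e\in A^\alpha$.

(i) Suppose that $A\rtimes_\alpha\R$ is simple, and let $I\subseteq\R$ be a non-empty open set. Then there is a column $c$ over $eA$, with compact spectrum in $I$, such that $c^*c\geq1$.

(ii) Let $c$ be a column over $eA$ with compact spectrum contained in an open set $I$, and with $c^*c\geq1$. For every $\epsilon>0$ there is a column $c'$ over $eA$, with compact spectrum in $I$, such that $\|c'^*c'-1\|<\epsilon$ and $\|r(c')\|\leq\|r(c)\|$.
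\end{lemma}
\begin{proof}
(i) The elements $e(g\star x)$, with $x\in A$ and $\operatorname{supp}g\subset I$, generate an invariant left ideal. It suffices to show that this ideal contains $1$. Otherwise it is annihilated by an invariant state. In the covariant GNS representation of that state, $eg(H)x\Omega=e(g\star x)\Omega=0$ for all $x$. So $eg(H)$ acts as zero, contradicting the simplicity of $A\rtimes\R$.

(ii) Fix a mollifier $g$ with $\Sp(c)+\operatorname{supp}g\subset I$. Replacing $c$ by a concatenation $(N^{-1/2}\alpha_{t_j}(c))_{j\leq N}$, we can make $b=c^*c\geq1$ as nearly invariant as we wish, without increasing $\|c\|$ or $\|r(c)\|$. Then the contraction $g\star b^{-1/2}$ is close to $b^{-1/2}$, and we take $c'=c\,(g\star b^{-1/2})$.
\end{proof}

\section{Completely outer flows}\label{outer}
\subsection{A Dixmier property}
Complete outerness is invariant under cocycle conjugacy and under passage to invariant corners. It also passes to the dual flow.

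\begin{lemma}\label{dual}
If $\theta$ is a completely outer flow on a simple nuclear C$^*$-algebra $B$, then $B\rtimes_\theta\R$ is simple and $\hat\theta$ is completely outer.
\end{lemma}
\begin{proof}
For simplicity, take $C=\C$. Next, interchanging the two crossed products gives
\[
((B\rtimes\R)\otimes C)\rtimes_{\hat\theta\otimes\gamma}\R\cong(B\otimes(C\rtimes_\gamma\R))\rtimes_{\theta\otimes\hat\gamma^{-1}}\R .
\]
The ideals of the right side come from $\hat\gamma$-invariant ideals of $C\rtimes\R$, and these come from $\gamma$-invariant ideals of $C$.
\end{proof}

In the rest of this section, $A$ is unital, separable, simple, and nuclear, $\alpha$ is a flow on $A$, and $\omega$ is an invariant state. The covariant GNS representation of $\omega$ is on $\mathcal H_\omega$, with cyclic vector $\Omega$.

\begin{proposition}\label{dixmier}
The flow $\alpha$ is completely outer if and only if $A\rtimes\R$ is simple and there are contractive columns $w_n$ over $A$ such that
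\begin{equation}\label{D}
\Sp(w_n)\subseteq[-\tfrac1n,\tfrac1n]\quad\hbox{and}\quad\|w_n^*aw_n-\omega(a)1\|\to0\quad\hbox{for all }a\in A .
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $\alpha$ is completely outer, and fix $\epsilon>0$. The maps $a\mapsto w^*aw$, with $w$ a contractive column and $\Sp(w)\subseteq[-\epsilon,\epsilon]$, form a convex set. If $\omega(\cdot)1$ is not in its point-norm closure, it is separated from it by finitely many $a_j\in A$ and $\psi_j\in A^*$. The set is bounded and invariant under conjugation by $\alpha$, so the separation persists when the $\psi_j$ are averaged over a short time interval. They are then normal on a completion $M$, given by a regular covariant representation. It therefore suffices to approximate $\omega(\cdot)1$ in the point-$\sigma$-weak topology of $M$.

Let $U_t$ implement $\alpha_t$ on the standard space $L^2(M)$, and let $\xi$ be a cyclic and separating unit vector in the positive cone. Let $C$ be the algebra of elements of $M$ with norm continuous orbit, acting on the right. By complete outerness, $(A\otimes C)\rtimes\R$ acts faithfully on $L^2(M)$. So the state given by $\Omega\otimes\xi\in\mathcal H_\omega\otimes L^2(M)$ is a limit of convex combinations of vector states of $L^2(M)$. That is, there is a net of unit vectors $\zeta_i$ in finite sums of copies of $L^2(M)$ such that
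\begin{equation}\label{coarse}
\langle\zeta_i,a(U_t\zeta_i)y\rangle\to\omega(a)\langle\xi,(U_t\xi)y\rangle\qquad(a\in A,\ y\in C),
\end{equation}
locally uniformly in $t$. In particular, $\|U_t\zeta_i-\zeta_i\|\to\|U_t\xi-\xi\|$ locally uniformly. Comparing $y$ with $g\star y$ for mollifiers $g$, we see that $\langle\zeta_i,\zeta_iy\rangle\to\langle\xi,\xi y\rangle$ for all $y\in M$. After taking convex combinations, this convergence holds in the norm of $M_*$.

Write $\zeta_i=v_i|\zeta_i|$, with $v_i$ a contractive column over $M$. The Powers--St\o rmer inequality gives $\|\zeta_i-v_i\xi\|\to0$. By \eqref{coarse} and separability, we can extract a sequence with $v_n^*a\alpha_t(v_n)\to\omega(a)1$ $\sigma$-weakly for all $a$ and $t$. Taking $a=1$, we get $\alpha_t(v_n)-v_n\to0$ strongly. Hence $g\star v_n-v_n\to0$ strongly, for a mollifier $g$ supported in $[-\epsilon,\epsilon]$. Kaplansky's density theorem lets us replace $v_n$ in $g\star v_n$ by contractive columns over $A$. This proves \eqref{D}.

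Conversely, let $J$ be an ideal of $(A\otimes C)\rtimes\R$, and let $E=(\omega\otimes\id)\rtimes\R$ be the expectation onto $C\rtimes\R$. Given $q\in\R$, Lemma \ref{columns} provides columns $c_n$ with $c_n^*c_n\to1$ whose spectra shrink to $q$. Then $(w_nc_n)^*d(w_nc_n)\to\hat\gamma_q(E(d))$ for all $d$. Hence $E(J)=J\cap(C\rtimes\R)$, and this ideal is $\hat\gamma$-invariant, say equal to $I\rtimes\R$. Passing to $C/I$, we may assume that $E(J)=0$. Then $J$ vanishes in the tensor product of the GNS representation of $\omega$ with a faithful regular representation of $(C,\gamma)$. That tensor product is a faithful regular representation, so $J=0$.
\end{proof}

\begin{corollary}\label{cartan}
If $\alpha$ fixes a Cartan subalgebra of $A$ pointwise and $A\rtimes\R$ is simple, then $\alpha$ is completely outer.
\end{corollary}
\begin{proof}
By \cite{renault}, the Cartan subalgebra is the diagonal of a topologically principal twisted groupoid. A unit with trivial isotropy gives a character with a unique state extension $\omega$, which must be invariant. If $e_n$ are positive contractions of the diagonal, equal to $1$ near this unit and with shrinking supports, then $\|e_n(a-\omega(a))e_n\|\to0$. Choose non-zero $e_n'$ in the diagonal with $e_ne_n'=e_n'$. Lemma \ref{columns}, applied with $e=e_n'$, yields columns satisfying \eqref{D}.
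\end{proof}

\subsection{Weak containment}
By a \emph{correspondence} we mean a countably generated Hilbert $A$-module $X$, with a unital left action of $A$ and a flow $V$ that is compatible with $\alpha$ on both sides. Examples are $A$ itself, and $\mathcal H_\omega\otimes A$ with the left action on the first factor. Write $X\prec Y$ if, for all $x_1,\dots,x_m\in X$, the coefficients
\[
(a,t)\mapsto\langle x_j,aV_tx_k\rangle\qquad(j,k\leq m)
\]
can be approximated, uniformly on compact subsets of $A\times\R$, by the coefficients of vectors $y_1,\dots,y_m$ in a finite sum of copies of $Y$. This relation is transitive.

\begin{proposition}\label{containment}
If $\alpha$ is completely outer, then $X\prec\mathcal H_\omega\otimes A\prec A$ for every correspondence $X$.
\end{proposition}
\begin{proof}
Put $Y=\mathcal H_\omega\otimes A$. The substitution $\sum a_k\Omega\otimes b_k\mapsto\sum a_kw_nb_k$, with $w_n$ as in \eqref{D}, shows that $Y\prec A$.

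Let $\R$ act on $L^2(\R)$ by translation. Almost invariant vectors give $X\prec X\otimes L^2(\R)$. Since $A\rtimes\R$ is simple, its representation on $\mathcal H_\omega\otimes L^2(\R)$ is weakly contained in that on $\mathcal H_\omega$, so $Y\otimes L^2(\R)\prec Y$. It remains to prove that $X\otimes L^2(\R)\prec Y\otimes L^2(\R)$. The vectors $s\mapsto f(s)V_sx$, with $f\in\mathrm C_c(\R)$, span a dense subspace, and the coefficient of two of them is
\[
\int\overline{f(s)}f'(s-t)\,\alpha_s\big(\langle x,\alpha_{-s}(a)x'\rangle\big)\,ds .
\]
So we need only approximate the completely positive map $a\mapsto(\langle x_j,ax_k\rangle)_{j,k}$ by sums of such maps coming from $Y$. This is possible because the map approximately factors through matrix algebras, and $A$ acts faithfully on $\mathcal H_\omega$.
\end{proof}

\section{The von Neumann completions}\label{completions}
Throughout this section, $A$ is unital, separable, nuclear, and properly infinite, $A\rtimes_\alpha\R$ is simple, and $M$ is an ergodic completion. Let $v_1,v_2\in A$ be isometries with orthogonal ranges. Approximating $2^{-1/2}(v_1,v_2)$ and rescaling slightly, we get a column $s$ over $A$ and a number $R_0$ with
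\begin{equation}\label{cuntz}
\Sp(s)\subseteq[-R_0,R_0],\qquad s^*s\geq1,\qquad\|r(s)\|\leq\tfrac23 .
\end{equation}

Let us say that the flow on $M$ is \emph{properly infinite} if, for every normal state $\phi$ and every $\epsilon>0$, there is a contractive column $y$ over $M$ with
\[
\|\delta(y)\|<\epsilon,\qquad\phi(1-y^*y)<\epsilon,\qquad\phi(r(y))<\epsilon .
\]
We will show that if the flow is not properly infinite, then each $\alpha_t$ is approximately implemented in $M$ by almost invariant unitaries.

\subsection{Local traces}
Let $f$ be a non-zero invariant projection and $L>0$. An \emph{$L$-local trace at $f$} is a pair $(\psi,\phi)$ of normal positive functionals such that $\psi(1)=\psi(f)=1$ and
\[
\psi(y^*y)\leq\phi(yy^*)\quad\hbox{whenever }\Sp(y)\subseteq[-L,L].
\]
For a column $y$ with such spectrum we then have $\psi(y^*y)\leq\phi(r(y))$. The next lemma holds for any flow on a von Neumann algebra.

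\begin{lemma}\label{alternative}
There is a universal constant $C_0$ with the following property. If there is no $L$-local trace at $f$, then for every normal state $\phi$ and $\epsilon>0$ there is a contractive column $z=zf$ with
\[
\|\delta(z)\|\leq C_0L,\qquad\phi(f-z^*z)<\epsilon,\qquad\phi(r(z))<\epsilon .
\]
\end{lemma}
\begin{proof}
If $\Sp(y)\subseteq[-L,L]$, then $\delta(y)=\int k(t)\alpha_t(y)\,dt$, where $k(t)=L^2k_0(Lt)$ for a fixed Schwartz function $k_0$. Put $w(t)=(1+L^2t^2)^{-1}$. Then $w*|k|$ is at most a universal multiple of $Lw$. By the Cauchy--Schwarz inequality there is a universal $C_1$ such that, with $\eta=C_1L$,
\[
\int w(t)\,\alpha_t(\delta(y)^*\delta(y))\,dt\leq\eta^2\int w(t)\,\alpha_t(y^*y)\,dt .
\]
Call a column $y=yf$ \emph{slow} if $\delta(y)^*\delta(y)\leq\eta^2y^*y$. If $y=yf$ has spectrum in $[-L,L]$, then fine discretizations of $(w(t)^{1/2}\alpha_t(y))_t$, with a small multiple of $f$ appended, are slow. Consequently:
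\begin{enumerate}
\item[$(*)$] if $\psi',\phi'$ are normal and positive, $\psi'$ is supported in $f$, and $\psi'(y^*y)\leq\phi'(r(y))$ for all slow $y$, then $\psi'=0$.
\end{enumerate}
Indeed, otherwise $(\int w(t)\,\psi'\alpha_t\,dt,\int w(t)\,\phi'\alpha_t\,dt)$ would be a multiple of an $L$-local trace at $f$.

On slow columns consider
\[
J(y)=\phi\big(f(1+y^*y)^{-1}\big)+2\epsilon^{-1}\phi(r(y)).
\]
Take a minimizing sequence $(y_n)$ with $J(y_n)\leq J(0)\leq1$. Let $a$ be a $\sigma$-weak cluster point of $a_n=f(1+y_n^*y_n)^{-1}$. Append $\sqrt\tau\,y$ to $y_n$, where $y$ is slow and $\tau>0$. The resolvent identity gives
\[
\tau\,\phi(a_ny^*ya_n)\leq J(y_n)-\inf J+\tau^2\|y\|^4+2\tau\epsilon^{-1}\phi(r(y)).
\]
Let $n\to\infty$ and then $\tau\to0$. By the weak lower semicontinuity of a Hilbert space norm, $\phi(ay^*ya)\leq2\epsilon^{-1}\phi(r(y))$. Now $(*)$ implies that $\phi(a)=0$. So there is a slow $y$ with $\phi(r(y))\leq\epsilon/2$ and $\phi(f(1+b)^{-1})<\epsilon$, where $b=y^*y$.

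For $\lambda\geq1$ put $z_\lambda=y(\lambda+b)^{-1}$. Then
\[
\int_1^\infty z_\lambda^*z_\lambda\,d\lambda=b(1+b)^{-1},\qquad\int_1^\infty r(z_\lambda)\,d\lambda\leq r(y).
\]
Since $\pm\delta(b)\leq2\eta b$, we have $\delta(b)=b^{1/2}cb^{1/2}$ with $\|c\|\leq2\eta$. Also $\|z_\lambda b^{1/2}\|\leq1$. From
\[
\delta(z_\lambda)=\delta(y)(\lambda+b)^{-1}-z_\lambda b^{1/2}\,c\,b^{1/2}(\lambda+b)^{-1}
\]
we get $\delta(z_\lambda)^*\delta(z_\lambda)\leq9\eta^2z_\lambda^*z_\lambda$. A discretization of $(z_\lambda)_\lambda$ is the desired column, with $C_0=3C_1$.
\end{proof}

For a selfadjoint $h\in M$, let $\alpha^h$ denote the flow with generator $\delta+i[h,\cdot]$.

\begin{lemma}\label{plenty}
Suppose that the flow on $M$ is not properly infinite. Then, for every selfadjoint $h\in M$ and every $L$, the flow $\alpha^h$ has an $L$-local trace at each of its non-zero invariant projections.
\end{lemma}
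\begin{proof}
By Lemma \ref{alternative}, $\alpha$ has an $L_0$-local trace $(\psi,\phi)$ at $1$ for some $L_0>0$. Its translates by $\alpha$ are local traces too. Consider the functionals $\psi'=\psi\alpha_t(x^*\cdot x)$, where $x\in A$ has compact spectrum. The supremum of their supports is central and invariant, so it is $1$. Choose a countable faithful family of them.

For each such $\psi'$ and each mollifier $g$, there is a normal positive $\phi'$ such that
\begin{equation}\label{wide}
\psi'\big((g\star y)^*(g\star y)\big)\leq\phi'(r(y))\quad\hbox{for all columns }y .
\end{equation}
To see this, use a fixed finite partition of unity to write $(g\star y)x=\sum_{j=1}^my_j$, with $\Sp(y_j)$ within $L_0/2$ of a point $q_j$. Lemma \ref{columns} gives columns $c_j$ with $c_j^*c_j\geq1$ and spectrum within $L_0/2$ of $-q_j$. The left side of \eqref{wide} is at most $m\sum_j\phi\alpha_t(r(c_jy_j))$, and \eqref{rows} yields $\phi'$.

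Take mollifiers $g_m$ with $\int|t|\check g_m(t)\,dt\leq1/m$, so that $\|y-g_m\star y\|\leq\|\delta(y)\|/m$. Let $\phi_0$ be a faithful normal state dominating a multiple of each of the resulting countably many $\phi'$. If $z_n$ are contractive columns with $\sup\|\delta(z_n)\|<\infty$ and $\phi_0(r(z_n))\to0$, then \eqref{wide} shows that $z_n^*z_n\to0$ $\sigma$-weakly. The generators of $\alpha^h$ and $\alpha$ differ by a bounded map. So the conclusion of Lemma \ref{alternative} fails for $\alpha^h$, whatever $L$ and $f\neq0$ may be.
\end{proof}

\subsection{An invariant state}
We first find a corner of $M$ in which large frequencies of one sign are exponentially unlikely.

\begin{lemma}\label{walk}
Suppose that the flow on $M$ is not properly infinite. After possibly replacing $\alpha_t$ by $\alpha_{-t}$, there are a non-zero invariant projection $f$, a normal state $\psi$ on $fMf$, and constants $C,\kappa>0$ such that
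\begin{equation}\label{decay}
\psi(y^*y)\leq Ce^{-\kappa k}\|y\|^2\quad\hbox{if }y\in fMf,\ k\geq0,\hbox{ and }\Sp(y)\subseteq[-k-1,-k+1].
\end{equation}
\end{lemma}
\begin{proof}
Fix a real, even $g\in\mathrm C_c^\infty(-1,1)$ whose translates $g_j=g(\cdot-j)$ satisfy $\sum_{j\in\Z}g_j^2=1$. The spectrum of the power $s^m$ of the column \eqref{cuntz} grows linearly with $m$, whereas $\|r(s^m)\|\leq(2/3)^m$. Apply Lemma \ref{columns} (ii) to one sufficiently high power. We obtain an integer $R$ and columns $s_n$, $n\geq1$, such that
\[
\Sp(s_n)\subseteq[-R+2,R-2],\qquad\|s_n^*s_n-1\|\leq4^{-n},\qquad(2R+1)\|\check g\|_1^2\,\|r(s_n)\|\leq\tfrac12 .
\]
Let $\Sigma$ be the compact space of integer sequences $(j_n)_{n\geq1}$ with $|j_n-j_{n-1}|\leq R$, where $j_0=0$. For the initial segments $\mu$ of these sequences, define columns by
\[
c_\varnothing=1,\qquad c_{j_1\dots j_n}=g_{j_n}\star(s_nc_{j_1\dots j_{n-1}}).
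\]
The spectrum of $c_\mu$ is within $1$ of the last entry of $\mu$, so the same formula would give zero for a jump larger than $R$. By \eqref{rows},
\begin{equation}\label{total}
\sum_{|\mu|=n}\|r(c_\mu)\|\leq2^{-n}.
\end{equation}

Let $\mathbb E\colon M\to M^\alpha$ be the expectation defined by an invariant mean on $\R$. If $x$ has compact spectrum, then $\mathbb E((g_j\star x)^*(g_j\star x))=\mathbb E(x^*(g_j^2\star x))$. Hence, for $|\mu|=n-1$,
\[
\sum_j\mathbb E(c_{\mu j}^*c_{\mu j})=\mathbb E(c_\mu^*s_n^*s_nc_\mu),
\]
and this lies between $(1-4^{-n})\mathbb E(c_\mu^*c_\mu)$ and $(1+4^{-n})\mathbb E(c_\mu^*c_\mu)$. So for each cylinder set $[\mu]$ the norm limit
\[
\mathcal E([\mu]):=\lim_n\sum_{|\nu|=n}\mathbb E(c_{\mu\nu}^*c_{\mu\nu})
\]
exists. It extends to a positive $M^\alpha$-valued Borel measure on $\Sigma$, with $\mathcal E(\Sigma)\geq\frac12$ and $\mathcal E([\mu])\leq2\mathbb E(c_\mu^*c_\mu)$. If $(\psi,\phi)$ is an $L$-local trace and $\Sp(c_\mu)+\Sp(y)\subseteq[-L,L]$, we may test it on the columns $\alpha_t(c_\mu)y$ and take the mean over $t$. This gives
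\begin{equation}\label{cylinder}
\psi(y^*\mathcal E([\mu])y)\leq2\|\phi\|\,\|r(c_\mu)\|\,\|y\|^2 .
\end{equation}

Let $\Sigma_K$ be the set of sequences bounded by $K$. By \eqref{total} and \eqref{cylinder} with $y=1$, we have $\psi(\mathcal E(\Sigma_K))=0$ for every $(K+1)$-local trace $(\psi,\phi)$. Lemma \ref{plenty}, applied to the support of $\mathcal E(\Sigma_K)$, shows that $\mathcal E(\Sigma_K)=0$. So $\mathcal E$ is carried by the unbounded sequences. Reversing time if necessary, we may assume that $\mathcal E(\Sigma_+)\neq0$, where $\Sigma_+$ consists of the sequences that are unbounded above.

Choose a non-zero spectral projection $f$ dominated by a multiple of $\mathcal E(\Sigma_+)$, and an $(R+2)$-local trace $(\psi,\phi)$ at $f$. For $k>0$, each sequence in $\Sigma_+$ visits $[k,k+R]$ at some time $n\geq k/R$. Summing \eqref{cylinder} over the corresponding cylinders gives
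\[
\psi(y^*\mathcal E(\Sigma_+)y)\leq4\|\phi\|\,2^{-k/R}\|y\|^2
\]
when $\Sp(y)\subseteq[-k-1,-k+1]$. This implies \eqref{decay}.
\end{proof}

\begin{lemma}\label{passive}
If the flow on $M$ is not properly infinite, then $\alpha^h$ has an invariant normal state for some selfadjoint $h\in M$ with $\|h\|\leq1$.
\end{lemma}
\begin{proof}
The statement is symmetric under time reversal. Keep $f$, $\psi$, and $g$ from Lemma \ref{walk}, and put $N=fMf$ and $g_q=g(\cdot-q)$ for $q\in\R$. Then $\psi_1=2\pi\int\check g(t)^2\,\psi\alpha_t\,dt$ is a normal state of $N$. Let $\mathcal G$ be the group of unitaries of $N$ whose orbits are continuously differentiable in norm. For $u\in\mathcal G$, set
\[
W(u)=-i\psi_1(u^*\delta(u)),\qquad\psi_u=\psi_1(u^*\cdot u).
\]
Plancherel's theorem, applied to $t\mapsto\check g(t)\alpha_t(u)$ in the GNS space of $\psi$, gives
\[
W(u)=\int q\,\psi\big((g_q\star u)^*(g_q\star u)\big)\,dq .
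\]
By \eqref{decay}, $W$ is bounded below on $\mathcal G$. Moreover, $W(vu)=W(u)-i\psi_u(v^*\delta(v))$.

On the norm closure of $\{\psi_u\mid u\in\mathcal G\}$ define
\[
\overline W(\rho)=\lim_{\epsilon\to0}\inf\{W(u)\mid\|\psi_u-\rho\|<\epsilon\}.
\]
This function is lower semicontinuous, bounded below, and not identically infinite. It satisfies $\overline W(\rho(v^*\cdot v))=\overline W(\rho)-i\rho(v^*\delta(v))$ for $v\in\mathcal G$. By Ekeland's variational principle \cite{ekeland}, there is a state $\rho$ with $\overline W(\rho)<\infty$ and $\overline W(\rho')\geq\overline W(\rho)-\|\rho'-\rho\|$ for all $\rho'$. Take $v=e^{i\tau k}$, where $k=k^*\in N$ has compact spectrum, and let $\tau\to0$ from both sides. We get
\[
|\rho(\delta(k))|\leq\|\rho(i[\,\cdot\,,k])\| .
\]
The Hahn--Banach theorem, on the selfadjoint part of $N_*$, now gives a selfadjoint contraction $h\in N$ with $\rho(\delta(k)+i[h,k])=0$ for all such $k$. These $k$ span a core for $\delta$ on $N$. Hence $\rho(f\cdot f)$ is invariant under $\alpha^h$.
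\end{proof}

\subsection{The dichotomy}
A flow $\alpha$ on a von Neumann algebra is \emph{invariantly approximately inner} if for each $t$ there are unitaries $u_n$ with $\Ad u_n\to\alpha_t$ in the $u$-topology and $\alpha_{t'}(u_n)-u_n\to0$ $*$-strongly, locally uniformly in $t'$. We use two results from \cite[Section 4]{masuda-tomatsu}, for algebras with separable predual. First, $\alpha$ is invariantly approximately inner if and only if its dual flow has the von Neumann algebraic Rokhlin property. Second, the dual of the modular flow of an injective factor has this property. The latter fact rests on \cite{connes} and \cite{haagerup}.

\begin{theorem}\label{dichotomy}
The flow on $M$ is properly infinite or invariantly approximately inner.
\end{theorem}
\begin{proof}
Let $\tilde M=M\rtimes_\alpha\R$. The dual flow is ergodic on the center of $\tilde M$. Let $\Gamma\subseteq\R$ be the kernel of this action. If $\Gamma=0$, the action is free. The Rokhlin lemma for non-singular flows then provides approximate eigenunitaries in the center for every frequency, so $\alpha$ is invariantly approximately inner.

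Assume now that $\Gamma\neq0$ and that the flow is not properly infinite. We will show that $\alpha$ is a rescaled modular flow.

\emph{Step 1: an invariant local trace.} Take $h$ from Lemma \ref{passive}. In Steps 1 and 2, spectra, smoothing, and invariance refer to $\alpha^h$. Let $e$ be the support of an invariant normal state, and let $(\psi_0,\phi_0)$ be a $9$-local trace at $e$, given by Lemma \ref{plenty}. By the mean ergodic theorem on $eMe$, the time averages of $\psi_0$ converge in norm to an invariant normal state $\psi$. Let $\phi+\phi_{\mathrm s}$ be a weak$^*$ cluster point of the time averages of $\phi_0$, split into its normal and singular parts. Both parts are invariant under the flow and under mollification, and
\[
\psi(y^*y)\leq(\phi+\phi_{\mathrm s})(yy^*)\quad\hbox{if }\Sp(y)\subseteq[-9,9].
\]
There are projections $p_n\uparrow1$ with $\phi_{\mathrm s}(p_n)=0$ (\cite[Theorem III.3.8]{takesaki}). Put $x_n=g\star p_n$, with $g$ a mollifier supported in $[-1,1]$. Then $\phi_{\mathrm s}(x_n)=0$ and $x_n\to1$ strongly. Substituting $x_ny$ for $y$ and passing to the limit, we find that $(\psi,\phi)$ is an $8$-local trace.

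\emph{Step 2: a finite projection.} View $\tilde M$ as the crossed product by $\alpha^h=\Ad e^{it(H+h)}$. The dual weights $\hat\psi$ and $\hat\phi$ are finite on $1_{[-4,4]}(H+h)$. For $w=\int w(t)e^{it(H+h)}\,dt$, invariance gives
\[
\hat\psi(w^*w)=\int\psi(w(t)^*w(t))\,dt,\qquad\hat\phi(ww^*)=\int\phi(w(t)w(t)^*)\,dt .
\]
Let $w=\chi(H+h)w_0\chi(H+h)$, where $w_0\in\mathrm C_c(\R,M)$ and $\chi$ is a smooth function supported in $[-4,4]$ and equal to $1$ on $[-3,3]$. Then $\Sp(w(t))\subseteq[-8,8]$, so $\hat\psi(w^*w)\leq\hat\phi(ww^*)$. By Kaplansky's theorem, this inequality holds for all $w\in P\tilde MP$, where $P=1_{[-3,3]}(H+h)$. Since $\hat\psi(P)>0$, the projection $P$ cannot contain infinitely many orthogonal copies of itself. So $zP$ is finite for some non-zero central projection $z\in\tilde M$. As $\|h\|\leq1$, we have $1_{[-1,1]}(H)\wedge(1-P)=0$. Hence $z1_{[-1,1]}(H)$ is finite. It is non-zero because $A\rtimes\R$ is simple.

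\emph{Step 3: the trace is scaled.} By ergodicity, $\tilde M$ is semifinite. Since $\Gamma\neq0$, either $\tilde M$ is a factor or the dual flow is induced from an automorphism of a factor. In both cases there are a faithful normal semifinite trace $\Tr$ and $\beta\in\R$ with $\Tr\circ\hat\alpha_p=e^{-\beta p}\Tr$.

Put $m(I)=\Tr(z1_I(H))$. Shrinking $z$, we may assume that $0<m([-1,1])<\infty$. Since $A\rtimes\R$ is simple, $\Tr(z\,\cdot)$ is finite on its Pedersen ideal, and so $m$ is finite on bounded intervals. Using the powers of the column \eqref{cuntz} and the trace property, we get
\[
m([-1,1])\leq(\tfrac23)^n\,m([-1-nR_0,1+nR_0])\quad\hbox{for all }n .
\]
If $\beta$ were $0$, then $m$ would be $\Gamma$-periodic and the right side would tend to $0$. Therefore $\beta\neq0$.

The weight $\Tr(e^{-\beta H}\cdot)$ is invariant under the dual flow, so it is the dual of a weight $\varphi$ on $M$ (\cite[Theorem X.2.3]{takesaki}). Its modular flow restricts to $\sigma^\varphi_t=\alpha_{-\beta t}$. Modular flows fix the center, so $M$ is a factor. It is injective because $A$ is nuclear. The results quoted above now apply.
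\end{proof}

\section{Proof of the classification}\label{proofofmain}
In Subsections \ref{bal}--\ref{unitaries}, $\alpha$ is a completely outer flow on a unital Kirchberg algebra $A$, and $t\in\R$ is fixed. We write
\[
d_a(x)=xa-\alpha_t(a)x .
\]

\subsection{Balanced columns}\label{bal}
\begin{proposition}\label{balanced}
For every finite $F\subset A$ and $\epsilon>0$ there is a column $x$ over $A$ with $\Sp(x)\subseteq[-\epsilon,\epsilon]$ such that
\[
\|x^*x-1\|<\epsilon,\qquad\|r(x)\|<1+\epsilon,\qquad\|d_a(x)\|^2+\|r(d_a(x))\|<\epsilon\quad(a\in F).
\]
\end{proposition}
\begin{proof}
Fix a mollifier $g$ supported in $[-\epsilon,\epsilon]$. For a column $x$ put
\[
Q(x)=\sum_{a\in F}\int e^{-|u|/2}\big(d_{\alpha_u(a)}(x)^*d_{\alpha_u(a)}(x)+r(d_{\alpha_u(a)}(x))\big)\,du .
\]
Consider the convex cone of triples $(x^*x,\,r(x)+b,\,Q(x)+b')$, where $b,b'\in A^+$ and $x$ is a column over $g\star A$. It suffices to show that $(1,1,0)$ is in its closure. Indeed, $a$ is close to the average of $\alpha_u(a)$ over a short interval. So if $x^*x$ and $r(x)$ stay bounded and $Q(x)\to0$, then $d_a(x)\to0$ and $r(d_a(x))\to0$.

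Suppose that $(1,1,0)$ is not in the closure. Then there are a selfadjoint functional $\psi$ and positive functionals $\phi,\rho$ on $A$, with $\psi(1)>\phi(1)$, such that
\begin{equation}\label{separate}
\psi(x^*x)\leq\phi(r(x))+\rho(Q(x))\quad\hbox{for all columns $x$ over }g\star A .
\end{equation}
We have $Q(\alpha_u(x))\leq e^{|u|/2}\alpha_u(Q(x))$. So we may replace the three functionals by
\[
\int e^{-|u|}\psi\alpha_u\,du,\qquad\int e^{-|u|}\phi\alpha_u\,du,\qquad\int e^{-|u|/2}(\rho+\phi+|\psi|)\alpha_u\,du .
\]
After rescaling, $\rho$ is a state, $\rho\alpha_u\leq e^{|u|}\rho$, $-\rho\leq\psi\leq\rho$, and $0\leq\phi\leq\rho$. The triples that satisfy these conditions and \eqref{separate} form a weak$^*$ compact convex set. Choose an extreme point with $\psi(1)>\phi(1)$.

The weak closure $M$ of $A$ in the GNS representation of $\rho$ is a completion, and the three functionals are normal on it. By Kaplansky's theorem, \eqref{separate} holds for columns over $g\star M$. Cutting the triple by an invariant central projection preserves all the inequalities. By extremality, $M$ is therefore ergodic. We apply Theorem \ref{dichotomy}.

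Suppose that the flow on $M$ is invariantly approximately inner. Take unitaries $u_n$ as in the definition, and put $x_n=g\star u_n$. These are contractions with $x_n-u_n\to0$ $*$-strongly. Hence $x_n^*x_n\to1$ and $Q(x_n)\to0$ $\sigma$-weakly. Then \eqref{separate} gives $\psi(1)\leq\phi(1)$, a contradiction.

Suppose that the flow on $M$ is properly infinite. By \eqref{rows}, there is a normal positive $\phi_1$ such that, when \eqref{separate} is applied to $g\star x$, the terms involving $r(\cdot)$ add up to at most $\phi_1(r(x))$. The remaining terms are integrals that depend only on the function $(a,u)\mapsto x^*a\alpha_u(x)$.

Let $\zeta=\sum_ka_k\Omega\otimes b_k$ be a vector in a finite sum of copies of $\mathcal H_\omega\otimes A$, where the $a_k$ are columns and $b_k\in A$. With $w_n$ as in \eqref{D}, set
\[
x_n=\sum_ka_kw_ny_nb_k .
\]
Here $y_n$ are contractive columns over $M$ with $\|\delta(y_n)\|\to0$ and $y_n^*y_n\to1$ strongly. Since $y_n$ is chosen after $w_n$, proper infiniteness also lets us arrange that $\phi_1(r(x_n))\to0$. The sequence $(x_n)$ is bounded, and $x_n^*a\alpha_u(x_n)\to\langle\zeta,aV_u\zeta\rangle$ $\sigma$-weakly. Applying \eqref{separate} to $g\star x_n$ and taking the limit, we obtain
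\[
\psi(\langle g\star\zeta,g\star\zeta\rangle)\leq\sum_{a\in F}\int e^{-|u|/2}\|d_{\alpha_u(a)}(g\star\zeta)\|^2\,du .
\]
By Proposition \ref{containment}, this inequality extends to the vectors of every correspondence. Apply it to the vector $1$ of the module $A$ with left action $a\cdot b=\alpha_{-t}(a)b$. The right side vanishes, so $\psi(1)\leq0$. This is again a contradiction.
\end{proof}

\subsection{Comparison}\label{comp}
Assume from now on that $\alpha$ has the form $\alpha_0\otimes\id_{\JS}$. Put $\pi(a)=\mathrm{diag}(a,\alpha_t(a))$ and
\[
\mathcal L=\M_2(A_\infty^\alpha)\cap\pi(A)',\qquad p=e_{11},\qquad q=e_{22}.
\]
Our aim is to show that $p$ and $q$ are equivalent in $\mathcal L$.

Every separable subset of $\mathcal L$ commutes with a unital copy of $\JS$ in $\mathcal L$. By \cite[Theorem 4.5]{rordam}, the Cuntz semigroup of $\mathcal L$ is almost unperforated. We use this in the following form (\cite[Proposition 6.2]{ers}): if $c$ is full and, for some $\vartheta<1$, we have $d_\sigma(b)\leq\vartheta\, d_\sigma(c)$ for all normalized quasitraces $\sigma$, then $b\cuntzle c$. Here $d_\sigma$ is the dimension function of $\sigma$.

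We also need \cite[Theorems 4.5 and 8.7]{haagerup-thorbjornsen}. Let $a_1,\dots,a_m$ be rectangular matrices over an exact C$^*$-algebra, and put $\lambda=\|\sum a_i^*a_i\|$ and $\mu=\|\sum a_ia_i^*\|$. Let $S_N=\sum a_i\otimes Y_i$, where the $Y_i$ are independent $N\times N$ matrices with independent complex Gaussian entries of variance $1/N$. Then, almost surely,
\[
\limsup\|S_N\|\leq\sqrt\lambda+\sqrt\mu .
\]
If moreover $\sum a_i^*a_i=\lambda1$ and $\lambda\geq\mu$, then almost surely the minimum of the spectrum of $S_N^*S_N$ has limit inferior at least $(\sqrt\lambda-\sqrt\mu)^2$.

\begin{lemma}\label{comparison}
If $k<l$, then $p^{\oplus k}\cuntzle q^{\oplus l}$ and $q^{\oplus k}\cuntzle p^{\oplus l}$ in $\mathcal L$. In particular, $p$ and $q$ are full, and every normalized quasitrace takes the value $\frac12$ on both.
\end{lemma}
\begin{proof}
By symmetry, we need only prove the first relation. Let $x$ be given by Proposition \ref{balanced} for $(F,\epsilon)$, with $\epsilon$ small. Consider the matrices $x_i\otimes e_{jj'}$, where $j\leq2l$ and $j'\leq2k+1$. Their two sums of squares are $2l\,x^*x\otimes1$ and $(2k+1)\,r(x)\otimes1$. Apply the upper estimate to them and to the $d_a(x_i)\otimes e_{jj'}$, and the lower estimate to the $x_i(x^*x)^{-1/2}\otimes e_{jj'}$, all with the same Gaussian matrices. For some $N\geq k$ we obtain a matrix $S$ over $A$, of size $2lN\times(2k+1)N$, with
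\begin{equation}\label{S}
c^{-1}\leq S^*S\leq c,\qquad\|d_a(S)\|\leq c\sqrt\epsilon\quad(a\in F),\qquad\Sp(S)\subseteq[-\epsilon,\epsilon].
\end{equation}
The constant $c$ depends only on $k$ and $l$. Put $n=2N$. Deleting some columns, we may assume that $S$ has size $ln\times k(n+1)$.

It remains to remove the dependence on $n$. By strict comparison in $\JS$, there are positive contractions $e,e'\in\JS$ with $ee'=e'$, $e^{\oplus n}\cuntzle1$, and $1\cuntzle e'^{\oplus(n+1)}$; we may take $e=f(e'')$, with $f$ vanishing near $0$ and $e''^{\oplus n}\cuntzle1$. So there are an isometric column $v$ of length $n+1$ with $ev=v$, and a row $w$ of length $n$ with $w^*w=e^{\oplus n}$. Embed $\JS$ in $A^\alpha$ so that these elements commute with the entries of $S$ as nearly as we wish. Then $w^{\oplus l}Sv^{\oplus k}$ has size $l\times k$ and satisfies \eqref{S} with $2c$ in place of $c$. Let $F$ increase to a dense set and let $\epsilon\to0$. The resulting sequence defines a matrix over $q\mathcal Lp$ whose polar part embeds $p^{\oplus k}$ in $q^{\oplus l}$.
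\end{proof}

\subsection{Unitary intertwiners}\label{unitaries}
Let $\mathcal U$ be the universal unital C$^*$-algebra generated by two projections $P$ and $Q$, with the trivial flow. Let $\mathcal U_0$ be the ideal generated by $P-Q$, or equivalently by the central element $(P-Q)^2$.

\begin{lemma}\label{stable}
Suppose that $\mathrm{KK}(A,A)=0$. For every finite $F\subset A$ and $\epsilon>0$ there are $n\in\N$ and $k\in\M_{1+n}(A\otimes\mathcal U_0)$ such that $T=(P\oplus1_n)+k$ satisfies
\[
\|T^*T-P\oplus1_n\|<\epsilon,\quad\|TT^*-Q\oplus1_n\|<\epsilon,\quad\|[T,a]\|<\epsilon,\quad\|\alpha_u(T)-T\|<\epsilon
\]
for all $a\in F$ and $|u|\leq1$.
\end{lemma}
\begin{proof}
Restriction $\mathrm{KK}^\R\to\mathrm{KK}$ is an isomorphism (\cite[Theorem 5.8]{kasparov}). So the Cuntz pair $(\id_A,0)$, with trivial cocycles, has zero class in $\mathrm{KK}^\R(A,A)$. In the language of Hilbert modules, the stable uniqueness theorem of \cite{gabe-szabo} then provides the following:
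\begin{enumerate}
\item an equivariant Hilbert $A$-module $E=A\oplus X\oplus X_0$, where $X$ is a correspondence with left action $\theta$;
\item unitaries $v_m\in1+\K(E)$, asymptotically invariant locally uniformly in time, with $v_m\rho_1(a)v_m^*\to\rho_0(a)$, where $\rho_1=\id\oplus\theta\oplus0$ and $\rho_0=0\oplus\theta\oplus0$.
\end{enumerate}
For $G\in\{P,Q\}$, set
\[
\rho_G=\rho_1\otimes G+\rho_0\otimes(1-G),\qquad v_{m,G}=v_m\otimes G+1\otimes(1-G).
\]
Then $v_{m,G}$ asymptotically conjugates $\rho_G$ to $\rho_0\otimes1$, and $v_{m,Q}^*v_{m,P}\in1+\K(E)\otimes\mathcal U_0$. So for large $m$ the operator
\[
\rho_Q(1)v_{m,Q}^*v_{m,P}\rho_P(1)=(P\oplus1_X)+k_0,\qquad k_0\in\K(A\oplus X)\otimes\mathcal U_0,
\]
satisfies the four required estimates with $X$ in place of $A^n$. The four elements whose norms are estimated lie in $\K(A\oplus X)\otimes\mathcal U$.

By Proposition \ref{containment}, applied to a dense sequence in $X$, there is a map $\iota\colon X\to\prod_jA^{n_j}/\bigoplus_jA^{n_j}$ that preserves all coefficients and takes values in equicontinuous sequences. Expanding norms shows that $\iota$ is an equivariant bimodule isometry. It induces an equivariant homomorphism
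\[
\K(A\oplus X)\to\prod\nolimits_j\M_{1+n_j}(A)\Big/\bigoplus\nolimits_j\M_{1+n_j}(A),
\]
which is an $A$-bimodule map and is the identity on the corner $A$. Tensor it with $\id_{\mathcal U}$, lift the image of $k_0$ to an equicontinuous sequence, and take $k$ to be a sufficiently late term.
\end{proof}

\begin{theorem}\label{representable}
If $\alpha$ is a completely outer, $\JS$-stable flow on $\OO$, then its dual flow has the Rokhlin property.
\end{theorem}
\begin{proof}
We may assume that $\alpha=\alpha_0\otimes\id_{\JS}$, and use the notation of Subsection \ref{comp}. Given $(F,\epsilon)$, take $n$, $k$, and $T$ from Lemma \ref{stable}. Perturbing $k$, we may assume that $f((P-Q)^2)k=k$ for a continuous $f\colon[0,1]\to[0,1]$ that vanishes near $0$.

Put $\eta=1/(4n)$. In a unital copy of $\JS$ in $\mathcal L$ that commutes with $p$, choose positive contractions with
\[
e_1e_2=e_1,\qquad e_2e_3=e_2,\qquad d_\tau(e_1)>1-\eta,\qquad d_\tau(e_3)<1,
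\]
where $\tau$ is the unique quasitrace of $\JS$. By Lemma \ref{comparison}, $pe_3\cuntzle q$. Hence there is $x\in q\mathcal Lp$ with $x^*x=pe_2$. Set
\[
b=(p-x^*x)+(q-xx^*),\qquad c=xe_1x^*,\qquad W=b^{1/2}+x-x^*,\qquad p'=WpW^* .
\]
Then $W$ is a unitary, $(p'-q)^2=b$, and $bc=0$. Consequently $p'c=qc=c$. The element $c$ is Cuntz equivalent to $pe_1$, so it is full. For each normalized quasitrace $\sigma$ we have $d_\sigma(c)>(1-\eta)/2$. Since $p-x^*x$ is orthogonal to $pe_1$ and $q-xx^*$ is orthogonal to $c$, we also have $d_\sigma(b)<\eta$. Therefore $b^{\oplus n}\cuntzle c$. So there are $R_1,\dots,R_n\in\overline{c\mathcal L}$ with $R_i^*R_j=\delta_{ij}f(b)$.

Map $A\otimes\mathcal U$ equivariantly to $\M_2(A_\infty)$ by $a\mapsto\pi(a)$, $P\mapsto p'$, $Q\mapsto q$, and keep the names $k$ and $T$ for the images. The row $D=(1,R_1,\dots,R_n)$ satisfies
\[
\|D\|^2\leq2,\qquad p'D=D(p'\oplus1_n),\qquad k^*D^*Dk=k^*k,\qquad kD^*Dk^*=kk^* .
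\]
For $T'=p'+DkD^*$, these relations give
\[
T'^*T'-p'=D(T^*T-p'\oplus1_n)D^*,\qquad T'T'^*-q=D(TT^*-q\oplus1_n)D^* .
\]
The entries of $D$ lie in $\mathcal L$, as does $W$. So, up to errors of at most $2\epsilon$, the element $T'W$ is a partial isometry from $p$ to $q$ that commutes with $\pi(F)$ and is fixed by $\alpha_u$ for $|u|\leq1$.

Since $(F,\epsilon)$ is arbitrary, there are unitaries $u_j\in A$ with $u_jau_j^*\to\alpha_t(a)$ for all $a\in A$ and $\max_{|u|\leq1}\|\alpha_u(u_j)-u_j\|\to0$. The unitary multipliers $z_j=u_j^*e^{itH}$ asymptotically commute with $A\rtimes\R$, and $\hat\alpha_s(z_j)=e^{ist}z_j$. Multiplying them by a suitable almost invariant, quasicentral approximate unit gives the unitary required for the frequency $t$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{rokhlin}}
We collect the known classification results that we need. Let $B$ and $B'$ be separable, simple, nuclear, stable, $\JS$-stable C$^*$-algebras that are $\mathrm{KK}$-equivalent to $0$.
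\begin{enumerate}
\item[(C)] Rokhlin flows on $B$ and $B'$ are cocycle conjugate if they induce conjugate actions on $\T(B)$ and $\T(B')$.
\end{enumerate}
Indeed, if the cones are non-zero, then the algebras are stably projectionless. They have finite nuclear dimension by \cite{castillejos-evington} and are isomorphic by \cite{egln}, and (C) is \cite[Theorem C]{szabo}. If the cones are zero, then both algebras are purely infinite \cite{rordam}, hence isomorphic to $\OO\otimes\K$, and (C) follows from \cite[Theorem B]{szabo}.

\begin{proof}[Proof of Theorem \ref{main}]
Cocycle conjugate flows have conjugate dual flows, which gives one implication. Conversely, let $\alpha$ and $\alpha'$ have conjugate flows of traces. Their crossed products are simple, nuclear, and $\JS$-stable, and they are $\mathrm{KK}$-equivalent to $0$ by the Connes--Thom isomorphism \cite{fack-skandalis}. By Theorem \ref{representable} and (C), the flows $\hat\alpha\otimes\id_\K$ and $\hat\alpha'\otimes\id_\K$ are cocycle conjugate. By Takai duality, so are $\alpha\otimes\id_\K$ and $\alpha'\otimes\id_\K$.

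All non-zero projections of $\OO\otimes\K$ are unitarily equivalent in the multiplier algebra. We may therefore assume that the conjugating automorphism fixes $1\otimes e_{11}$. The cocycle then commutes with this projection. Cutting down by it shows that $\alpha$ and $\alpha'$ are cocycle conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rokhlin}]
Suppose that the three conditions hold. Then $B\rtimes\R$ is simple, nuclear, $\JS$-stable, traceless, and $\mathrm{KK}$-equivalent to $0$. So it is purely infinite, and each of its non-zero unital corners is isomorphic to $\OO$. After a cocycle perturbation, $\hat\theta$ fixes a non-zero projection, and thus restricts to a flow $\alpha$ on $\OO$. This flow is completely outer by Lemma \ref{dual}. By Takai duality, $\hat\alpha\otimes\id_\K$ is cocycle conjugate to $\theta\otimes\id_\K$. Theorem \ref{representable}, applied to $\alpha\otimes\id_{\JS}$, shows that $\theta\otimes\id_{\JS}$ has the Rokhlin property. Hence so does $\theta$.

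The converse is essentially known. A Rokhlin flow on a $\JS$-stable algebra is $\JS$-stable by \cite{szabo-dim}. If contractions $v_n\in B$ represent a Rokhlin unitary of frequency $p$, then $v_n^*dv_n$ converges to the image of $d$ under the dual automorphism at $p$, for every $d\in(B\otimes C)\rtimes\R$. So all ideals of $(B\otimes C)\rtimes\R$ are invariant under the dual flow, and $\theta$ is completely outer. By lower semicontinuity, all traces of $B\rtimes\R$ are invariant under $\hat\theta$ too. They are therefore dual to $\theta$-invariant traces of $B$, which are zero by hypothesis.
\end{proof}

\begin{remark}\label{range}
Let $\gamma$ be any flow without non-zero invariant traces on a separable, simple, nuclear C$^*$-algebra $C$. Tensor it with $\id_\W$ and with a Rokhlin flow on an irrational rotation algebra \cite{kishimoto96}. The proof just given shows that the action induced by $\gamma$ on $\T(C)$ is the flow of traces of one of the flows classified in Theorem \ref{main}.
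\end{remark}

\section{The crossed products $\OO\rtimes_\lambda\R$ and trace-scaling flows}\label{crossed}
\subsection{Quasi-free flows}
Let $s_1,s_2$ be the generators of $\OO$. Let $\lambda_1,\lambda_2>0$ have irrational ratio, and consider the quasi-free flow
\[
\alpha_t(s_j)=e^{i\lambda_jt}s_j .
\]
Its crossed product is simple \cite{kishimoto80} and stable, and has a unique trace $\tau$ up to scalars \cite{kishimoto-kumjian}. We have $\tau\circ\hat\alpha_p=e^{-\beta p}\tau$, where the inverse temperature $\beta$ is determined by $e^{-\beta\lambda_1}+e^{-\beta\lambda_2}=1$. The flow fixes the standard diagonal, so it is completely outer by Corollary \ref{cartan}.

\begin{lemma}\label{qfstable}
The flow $\alpha$ is $\JS$-stable.
\end{lemma}
\begin{proof}
Put $A=\OO$ and $\mathcal F=A_\infty\cap A'$. It suffices to find a unital homomorphism $\M_2\oplus\M_3\to\mathcal F^\alpha$. Indeed, commuting copies of it give a unital embedding of $\JS$ (\cite{dadarlat-toms}), and the absorption theorem of \cite{szabo-ssa} then applies.

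We use the fermionic picture of the shift, as in \cite{bkrs}. Let $c_1,c_2,\dots$ be the Jordan--Wigner annihilation operators of the UHF core of $\OO$, with $c_1=s_1s_2^*$. They have frequency $-\mu$, where $\mu=\lambda_2-\lambda_1$. On even polynomials in the $c_j$ and $c_j^*$, the endomorphism $x\mapsto\sum s_ixs_i^*$ acts as the shift $c_j\mapsto c_{j+1}$. Take $N$ orthonormal vectors of $\ell^2(\N)$ that are asymptotically shift invariant. They give a unital equivariant copy in $\mathcal F$ of the even CAR algebra on $N$ modes. Its fixed point algebra is $\bigoplus_{j=0}^N\M_{\binom Nj}$. Only the summands $j=0$ and $j=N$ are one-dimensional, and we must absorb them into the others.

Apply Proposition \ref{containment} to the correspondence $A$ with the flow $e^{-2i\mu t}\alpha_t$. It gives an isometric column $v$, of some length $n$, that commutes with a given finite set and satisfies $\alpha_t(v)\approx e^{-2i\mu t}v$ for $|t|\leq1$, as accurately as we wish. Choose $N\geq5$ with $\binom N2\geq2n+2$. Let $e$ be the unit of the summand $j=0$. Choose partial isometries $z_1,\dots,z_{2n}$ in the even CAR algebra, with initial projection $e$ and with orthogonal ranges in the summand $j=2$. They have frequency $2\mu$. Put
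\[
y=\sum_{i\leq n}z_iv_i,\qquad m=\sum_{i\leq n}z_{n+i}z_i^* .
\]
Then $m\in\mathcal F^\alpha$, while $y$ is an almost central, almost invariant partial isometry with $y^*y=e$ and $yy^*\leq m^*m$. The elements $y$ and $my$ generate a copy of $\M_3$. The element $m(1-yy^*)$ is zero or generates an orthogonal copy of $\M_2$. What remains of the summand $j=2$ is a matrix algebra of size at least $2$.

Treat the summands $j=N$ and $j=N-2$ in the same way, with the opposite frequency and $N$ large enough for both. Every matrix algebra of size at least $2$ receives a unital homomorphism from $\M_2\oplus\M_3$. We thus obtain unital homomorphisms $\M_2\oplus\M_3\to A_\infty$ that are as nearly central and invariant as we wish. A diagonal argument completes the proof.
\end{proof}

\begin{corollary}\label{quasifree}
The crossed product of $\OO$ by each of these quasi-free flows is isomorphic to $\W\otimes\K$. Two of the flows are cocycle conjugate if and only if they have the same inverse temperature. Up to time reversal and cocycle conjugacy, they are the only completely outer, $\JS$-stable flows on $\OO$ whose crossed product has a unique non-zero trace up to scalars.
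\end{corollary}
\begin{proof}
The first assertion follows from Lemma \ref{qfstable}, \cite{castillejos-evington}, and \cite{egln}. A flow on a one-dimensional cone is multiplication by $e^{-\beta p}$. For the flow of traces of a flow on $\OO$ we have $\beta\neq0$, since $\OO$ has no tracial state. Every $\beta>0$ is attained by a quasi-free flow. The other assertions now follow from Theorem \ref{main}.
\end{proof}

\subsection{Trace-scaling flows}
\begin{corollary}\label{scaling}
Up to cocycle conjugacy, there is exactly one flow $\theta$ on $\W\otimes\K$ with $\tau\circ\theta_t=e^{-t}\tau$ that is completely outer and $\JS$-stable and has a traceless crossed product.
\end{corollary}
\begin{proof}
By Theorem \ref{rokhlin}, such a flow has the Rokhlin property, so uniqueness follows from (C). The dual of a quasi-free flow with $\beta=1$ is an example, by Lemmas \ref{dual} and \ref{qfstable} and Corollary \ref{quasifree}.
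\end{proof}

\end{document}
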